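\documentclass[reqno]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm0}{Theorem}
\newcommand{\C}{\mathbf{C}}
\newcommand{\D}{\mathbf{D}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\kk}{\mathbf{k}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\pole}{pole}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\area}{area}

\title[Measures of Maximal Entropy for Rational Surface Maps]
{Measures of Maximal Entropy for Rational Surface Maps without Stability or Finite Energy}
\author{Claude}
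\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{0. Introduction}
\noindent Let $f$ be a dominant rational self-map of a smooth complex projective surface $X$, with indeterminacy set $I(f)$, and let $\omega$ be a K\"ahler form. The complexity of $f$ is governed by its topological degree $\lambda_2$ and its first dynamical degree
$\lambda=\lim(\int f^{n*}\omega\wedge\omega)^{1/n}$.
By an invariant measure we mean a probability measure $\nu$ with $\nu(I(f))=0$ and $f_*\nu=\nu$. Its entropy satisfies $h_\nu(f)\le h_{\rm top}(f)\le\log\max(\lambda,\lambda_2)$, by [DS] and [G1]. Guedj [G1] conjectured that, when $\lambda\ne\lambda_2$, this bound is attained by a canonical measure which is mixing and hyperbolic. He proved this for $\lambda_2>\lambda$ in [G2]. Our subject is the other case,
\begin{equation}\label{small}
\lambda>\lambda_2 .
\end{equation}

The established approach is to construct invariant currents $T^\pm$ and intersect them. It rests on two hypotheses. The first is stability:
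\begin{equation}\label{stable}
(f^n)^*=(f^*)^n\quad\text{on }H^{1,1}(X).
\end{equation}
The second is a finite energy condition, which for birational maps was introduced by Bedford and Diller [BD] in the form
\begin{equation}\label{bd}
\sum_{n\ge0}\lambda^{-n}\log\dist(f^nI(f^{-1}),I(f))>-\infty .
\end{equation}
They obtained a mixing hyperbolic measure, and Dujardin [Du] showed that its entropy is $\log\lambda$. Diller, Dujardin and Guedj [DDG] extended the theory to non-invertible maps, assuming (\ref{stable}) and a weaker energy condition.

Neither hypothesis is automatic. A birational map can be made stable by blowing up [DF], but the maps of [BDJ] have no stable model. Diller and Roeder [DR] have treated toric maps of that kind by using their invariant two-form. Condition (\ref{bd}) is Diophantine. It holds on a suitable model for birational maps over number fields [JR], and for most complex embeddings of a finitely generated field [Li], but it can fail [Fa]. Luo and Zhou [LZ] recently proved that a stable map has at most one measure of entropy $\log\lambda$ satisfying an integrability condition. Their theorem does not address existence.

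Here we replace both hypotheses by a single algebraic one. A \emph{b-divisor} is a sum $D=\sum c_EE$, $c_E\ge0$, of curves lying in blow-ups of $X$, which has finite mass on each blow-up. It is \emph{nef} if its class on each blow-up is nef; precise definitions are in \S1. We call $f$ \emph{exceptional} if there is a nef b-divisor $D\ne0$ with
\begin{equation}\label{exc}
f^*D=\lambda D\qquad\text{or}\qquad f_*D=\lambda D .
\end{equation}
This is the analogue of having a totally invariant point in dimension one. The basic example is a stable polynomial map of $\PP^2$, for which $D$ comes from the line at infinity.

\begin{thm0}
Suppose that (\ref{small}) holds and that $f$ is not exceptional. Then $\lambda^{-n}f^{n*}\omega$ and $\lambda^{-n}f^n_*\omega$ converge to non-zero currents $T^+$ and $T^-$, and there is an invariant measure $\mu$ with the following properties.
\begin{itemize}
\item $\mu$ is mixing, gives no mass to curves, and $h_\mu(f)=h_{\rm top}(f)=\log\lambda$.
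\item For $\omega\wedge T^+$ almost every $x$, the measures $\frac1n\sum_{j<n}\delta_{f^jx}$ converge to $\mu$.
\item $\mu$ is hyperbolic of saddle type: for almost every orbit $(x_n)_{n\in\Z}$ in the natural extension, there is a basis $e^s,e^u$ of $T_{x_0}X$ with
\begin{align*}
\limsup_{n\to\infty}\tfrac1n\log\|Df^n_{x_0}e^s\|&\le-\tfrac12\log(\lambda/\lambda_2),\\
\limsup_{n\to\infty}\tfrac1n\log\|(Df^n_{x_{-n}})^{-1}e^u\|&\le-\tfrac12\log\lambda .
\end{align*}
\end{itemize}
\end{thm0}

The second property shows that $\mu$ is canonical. By Theorem \ref{sub}, our hypothesis amounts to a bound on the multiplicities of a single iterate. It therefore does not depend on how closely the orbits of indeterminacy points approach one another, or on whether they collide. In \S2 we check it for a map of [BDJ] and show that it holds throughout certain Zariski open families. We prove nothing about exceptional maps; the polynomial ones are covered by [FJ2] and [DDG]. We also leave aside the parts of Guedj's conjecture concerning uniqueness and periodic points.

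Energy remains the main tool, but we apply it to cutoff functions and never to the potentials of $T^\pm$. This produces a horseshoe with entropy close to $\log\lambda$. The convergence to $T^\pm$ is so fast that these currents must cross the horseshoe. It follows that definite proportions of the images and of the preimages of a curve are graphs crossing one bidisk transversally. We obtain $\mu$ by intersecting these graphs, in the spirit of [BLS], [Du] and [DDG].

The paper is organized as follows. \S1 recalls the spectral theory of [BFJ]. In \S2 we translate our hypothesis into a bound on multiplicities and an integral estimate. These give the speed of convergence to $T^\pm$ in \S3. The energy argument is in \S4, and the graphs are counted in \S5. We construct $\mu$ in \S6, prove mixing in \S7, and treat entropy and Lyapunov exponents in \S8.

\section{Currents and Cohomology Classes on Models}
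\noindent We assume (\ref{small}) throughout, and $C,c$ denote positive constants. Fix a countable algebraically closed field $\kk\subset\C$ over which $X$ and $f$ are defined. A \emph{model} is a surface obtained from $X$ by finitely many blow-ups at $\kk$-points. A \emph{prime divisor} is an irreducible curve, defined over $\kk$, in some model; we identify it with its strict transforms. There are countably many models and prime divisors.

Choose a curve $Y\subset X$, defined over $\kk$, outside of which $f$ is a local biholomorphism. After enlarging $Y$ we may assume that it is a hyperplane section for some projective embedding. We let $\omega$ be the Fubini--Study form and $H$ its class. Then $\omega=\int[L]\,dL$ is the average of the hyperplane sections $L$, and $\omega-[Y]=dd^cg$ with $g\ge1$. Put
$$U_n=\{x: f^jx\notin Y\text{ for }0\le j<n\}.$$

For a prime divisor $E\subset X'$, let $A(E)=1+\ord_EK_{X'/X}$ be its log discrepancy. If $Z$ is an effective divisor on any model, the standard lower bound for the log canonical threshold gives
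\begin{equation}\label{izumi}
\ord_EZ\le A(E)\max_a\mult_aZ .
\end{equation}
On suitable models, $f^n$ maps $E$ onto a prime divisor $f^nE$, with degree $d_n(E)$ and ramification index $e_n(E)$. We have $\sum_{f^nE=E'}d_n(E)e_n(E)=\lambda_2^n$.

A \emph{b-current} $R$ is a family of positive closed $(1,1)$ currents $R_{X'}$, one on each model, compatible with pushforward. We call $R_{X'}$ the trace of $R$ on $X'$. Convergence means convergence of every trace, and $\deg R=\int R_X\wedge\omega$. A current $S$ on one model determines a b-current $\overline S$ by pullback. Siu's theorem splits each b-current as a \emph{b-divisor} $\sum(\ord_ER)E$ plus a \emph{diffuse} b-current, that is, one which charges no prime divisor. A diffuse b-current consists of the strict transforms of its trace on $X$.

We set $(f_*R)_{X'}=f_*R_{X''}$, where $f:X''\to X'$ is holomorphic. We set $(f^*R)_{X'}=f^*R_{X''}$, where the rational map $f:X'\to X''$ contracts no curve. These operations are continuous, are compatible with iteration, and respect the splitting. They satisfy
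\begin{equation}\label{ord}
\ord_Ef^{n*}R=e_n(E)\ord_{f^nE}R,\qquad
\ord_{E'}f^n_*R=\sum_{f^nE=E'}d_n(E)\ord_ER .
\end{equation}
We write $P_+=\lambda^{-1}f^*$ and $P_-=\lambda^{-1}f_*$, and $P$ stands for either one.

The class $\{R\}$ is the family of classes $\{R_{X'}\}$, and $R$ is \emph{nef} if they are all nef. Since the intersection form on exceptional curves is negative definite,
\begin{equation}\label{dom}
R\le\overline{R_{X'}}\qquad\text{whenever $R$ is nef.}
\end{equation}
Let $\mathrm L^2$ be the completion of $\bigcup H^{1,1}(X',\mathbf R)$ in the norm $\|\alpha\|^2=2(\alpha\cdot H)^2/H^2-\alpha^2$. A nef class $\alpha$ belongs to $\mathrm L^2$, is the limit there of its traces, and satisfies $\|\alpha\|\le C\,\alpha\cdot H$. The following is from [BFJ, \S\S2--3].

\begin{thm}\label{bfj}
The operators $P_\pm$ are bounded and mutually adjoint on $\mathrm L^2$, and they preserve nef classes. There are nef classes $\theta^\pm=P_\pm\theta^\pm$ with $\theta^+\cdot\theta^-=1$ such that
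$$\|P_\pm^n\alpha-(\alpha\cdot\theta^\mp)\theta^\pm\|\le C(\sqrt{\lambda_2}/\lambda)^n\|\alpha\| .$$
\end{thm}

In particular $\lambda^{-n}\int f^{n*}\omega\wedge\omega$ has a positive limit.

\begin{lem}\label{diffuse}
A diffuse b-current is nef. If $f$ is not exceptional, then every nef b-current fixed by $P$ is diffuse.
\end{lem}

\begin{proof}
Curves of negative self-intersection are rigid, and hence defined over $\kk$. A positive closed current on a surface which charges no such curve has nef class [De1]. This gives the first assertion.

Now let $R=PR$ be nef. Its diffuse part is also nef and fixed, so both classes are multiples of $\theta^\pm$. The class of the divisorial part is then a multiple of $\theta^\pm$ of non-negative degree, and so it is nef. The divisorial part is fixed by $P$, so it vanishes.
\end{proof}

\begin{lem}\label{lelong}
Suppose that for each $n$ we have $R=P^nR_n$, where the $R_n$ are diffuse and have bounded degree. Then the Lelong numbers of $R_{X'}$ vanish except at $\kk$-points, and they are at most $\|\{R\}-\{R_{X'}\}\|$.
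\end{lem}

\begin{proof}
At a $\kk$-point, the Lelong number is the intersection of $\{R\}$ with the exceptional class over that point. This gives the bound.

Passing to a strict transform does not increase Lelong numbers, so those of the $R_n$ are bounded uniformly in $n$ and in the model. The maps used to define $(P^nR_n)_{X'}$ are holomorphic and finite at, respectively over, each point of $X'$ which is not a $\kk$-point. Their degree is $\lambda_2^n$. Pullback or pushforward by a finite germ multiplies Lelong numbers by at most the degree (see [De2]). The Lelong number of $R_{X'}$ at such a point is therefore $O((\lambda_2/\lambda)^n)$ for every $n$.
\end{proof}

\section{Multiplicities}
\noindent We define
$$c_n^+=\sup_E\frac{e_n(E)A(f^nE)}{A(E)},\qquad
c_n^-=\sup_{E'}\frac1{A(E')}\sum_{f^nE=E'}d_n(E)A(E).$$
Both sequences are submultiplicative. They play the part of the asymptotic multiplicities that Favre and Jonsson [FJ1] used for volume estimates of holomorphic maps.

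Call a function $u$ \emph{logarithmic} if on some model it has the local form $\sum a_i\log|z_i|+O(1)$, where the curves $\{z_i=0\}$ are prime divisors with normal crossings. Let $\pole_Eu$ be the coefficient of $-\log|z|$ at a generic point of $E=\{z=0\}$. Computing on that model shows that
\begin{equation}\label{int}
e^u\in L^1(X)\quad\text{if}\quad\pole_Eu<2A(E)\text{ for all }E .
\end{equation}
Let $f_*u$ denote the sum of $u$ over preimages. If $u$ is logarithmic, then so is $u\circ f$, and taking norms of local equations shows that $f_*u$ is too. Poles transform as in (\ref{ord}).

Define $J_n$ by $f^{n*}\omega^2=J_n\omega^2$. Then $\log J_n$ is logarithmic, $|\log J_1|\le Cg$, and a computation in local coordinates gives
\begin{equation}\label{jac}
\begin{split}
\tfrac12\pole_E(-\log J_n)&=e_n(E)A(f^nE)-A(E),\\
\tfrac12\pole_{E'}(f^n_*\log J_n)&=\sum_{f^nE=E'}d_n(E)A(E)-\lambda_2^nA(E').
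\end{split}
\end{equation}
Thus $c_n^\pm$ can be computed on one model with normal crossings, and it does not depend on $\kk$.

\begin{thm}\label{sub}
The map $f$ is not exceptional if and only if $\max(c_N^+,c_N^-)<\lambda^N$ for some $N$.
\end{thm}

\begin{proof}
If $D$ is as in (\ref{exc}), then $\ord_ED\le CA(E)$ by (\ref{izumi}) and (\ref{dom}). By (\ref{ord}), one of the sequences $c_n^\pm$ is then bounded below by $c\lambda^n$. By submultiplicativity it is bounded below by $\lambda^n$.

Suppose now that $f$ is not exceptional. Put $Y_n=P_\pm^n\overline{[Y]}$ and $p_n^\pm=\sup_E\ord_E(Y_n)/A(E)$. By (\ref{izumi}) and (\ref{dom}), $p^\pm_n$ is at most the largest Lelong number of $Y_n$ on any chosen model. In particular it is bounded. The chain rule and (\ref{jac}) give
\begin{equation}\label{cp}
c_N^+\le1+C\sum_{j<N}\lambda^jp_j^+,\qquad
c_N^-\le\lambda_2^N+C\sum_{j<N}\lambda_2^j\lambda^{N-j}p^-_{N-j}.
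\end{equation}

The sequence $Y_n$ has compact metrizable closure, and its classes converge to a multiple $\theta$ of $\theta^\pm$. Let $\mathbb P$ be a limit point of the measures $\frac1n\sum_{j<n}\delta_{Y_j}$. It is $P$-invariant, so its barycenter is a nef b-current fixed by $P$. The barycenter is diffuse by Lemma \ref{diffuse}. As there are countably many prime divisors, $\mathbb P$-almost every $R$ is diffuse. By invariance, almost every $R$ satisfies the hypothesis of Lemma \ref{lelong}.

Given $\epsilon>0$, choose $X'$ with $\|\theta-\theta_{X'}\|<\epsilon$. The b-currents whose Lelong numbers on $X'$ are all less than $\epsilon$ form an open set. This set has full measure for every such $\mathbb P$. Hence $p_n^\pm<\epsilon$ on a set of integers of density one, and so on arbitrarily long intervals. Taking $N$ at the end of such an interval in (\ref{cp}) gives $\liminf\lambda^{-N}c_N^\pm=0$. Submultiplicativity provides one $N$ for both signs.
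\end{proof}

\noindent{\bf Example.} Let $f=\gamma\circ h$ on $\PP^2$, where
$$\gamma(x,y)=\Big(-x\frac{1-x+y}{1-x-y},\,-y\frac{1+x-y}{1-x-y}\Big),\qquad h(x,y)=(xy^2,x^{-2}y).$$
Then $\lambda_2=5$, and $\lambda=6.857\ldots$ is transcendental [BDJ], so there is no stable model. Let $\Omega=dx\wedge dy/xy$. For a valuation $v=t\ord_E$ put
$$A(v)=tA(E),\qquad A_0(v)=t(1+\ord_E\Omega),\qquad z(v)=(v(x),v(y)).$$
Then $A$ is comparable to $A_0+|z|$. Both $\gamma$ and $h$ preserve $\Omega$ up to a constant, so they preserve $A_0$. The map $h$ multiplies $|z|$ by $\sqrt5$. The map $\gamma$ changes $z$ by $O(A_0)$, since each of the three lines in its formula has normal crossings with the coordinate triangle. Hence $cA(v)\le A(f^n_*v)\le C5^{n/2}A(v)$. This gives $c_n^\pm=O(5^n)$, so $f$ is not exceptional.

Note also that composing a plane map with an automorphism does not change $c_1^\pm$. So let $f$ be any non-exceptional plane map, and let $N$ be as in Theorem \ref{sub}. Our results apply to $\alpha\circ f^N$ for every $\alpha\in\mathrm{PGL}_3(\C)$ such that $\lambda(\alpha\circ f^N)>\max(c_N^+,c_N^-,\lambda_2^N)$. By the semicontinuity theorem of [X], these $\alpha$ form a non-empty Zariski open set.

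\medskip
From now on we assume that $f$ is not exceptional. Let $dV$ be the normalized volume of $X$. For a probability measure $\nu=\varrho\,dV$, put $\Ent\nu=\int\log\varrho\,d\nu$. Jensen's inequality gives
\begin{equation}\label{jensen}
\int u\,d\nu\le\Ent\nu+\log\int e^u\,dV .
\end{equation}

\begin{prop}\label{depth}
There is $\kappa\in(\lambda_2,\lambda)$ such that $c_n^\pm\le C\kappa^n$, and such that whenever $\int e^{|u|}dV\le2$,
$$\int\big(|u\circ f^n|+|f^n_*u|\big)\,d\nu\le C\kappa^n(1+\Ent\nu).$$
\end{prop}

\begin{proof}
The density of $f^N_*\nu$ is the sum of $\varrho/J_N$ over $\lambda_2^N$ preimages. The density of $\nu_N:=\lambda_2^{-N}f^{N*}\nu$ is $\lambda_2^{-N}J_N\,\varrho\circ f^N$. Hence
\begin{align*}
\Ent f^N_*\nu&\le\Ent\nu-\int\log J_N\,d\nu+N\log\lambda_2,\\
\lambda_2^N\Ent\nu_N&\le\lambda_2^N\Ent\nu+\int f^N_*\log J_N\,d\nu .
\end{align*}
By (\ref{int}) and (\ref{jac}), the functions $-(\log J_N)/c_N^+$ and $(f^N_*\log J_N)/c_N^-$ have integrable exponentials. So (\ref{jensen}) gives, for every $N$,
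$$\Ent f^N_*\nu\le(1+c_N^+)\Ent\nu+C_N,\qquad
\lambda_2^N\Ent\nu_N\le(\lambda_2^N+c_N^-)\Ent\nu+C_N .$$
By Theorem \ref{sub} and submultiplicativity, we can choose $N$ and $\kappa<\lambda$ with $\lambda_2^N+c_N^\pm\le\kappa^N$. Iterating, we find that $\Ent f^n_*\nu$ and $\lambda_2^n\Ent\nu_n$ are at most $C\kappa^n(1+\Ent\nu)$. Now apply (\ref{jensen}) to $|u|$ and the measures $f^n_*\nu$ and $\nu_n$.
\end{proof}

\section{Invariant Currents}
\noindent For a smooth $(1,1)$ form $\Phi$ on $X$, write $dd^c\Phi=\varrho\,dV$ and set
$$N(\Phi)=\sup_S|\langle S,\Phi\rangle|+(1+\|\varrho\|_{L^1})\log(3+\|\varrho\|_\infty),$$
where $S$ runs over the positive closed currents of mass one. What matters is that $\|\varrho\|_\infty$ enters only through its logarithm. We pair a b-current with $\Phi$ through its trace on $X$.

\begin{lem}\label{compare}
Let $R,R'$ be nef b-currents of degree at most one, with $\|\{R\}-\{R'\}\|<\epsilon\le1$. Then
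$$|\langle P^nR-P^nR',\Phi\rangle|\le C\big(\epsilon+(\kappa/\lambda)^n\big)N(\Phi).$$
\end{lem}

\begin{proof}
Choose $X'$ so that $\{R\}$ and $\{R'\}$ are within $\epsilon$ of their traces. By (\ref{dom}) and Theorem \ref{bfj}, $P^n(\overline{R_{X'}}-R)$ is positive and has degree at most $C\epsilon$. We may therefore replace $R,R'$ by $\overline{R_{X'}},\overline{R'_{X'}}$.

For a suitable $C$, the class $\{R_{X'}\}-\{R'_{X'}\}+C\epsilon H$ has positive square and positive degree. It thus contains a positive closed current $Q$, and on $X'$ we have
$$R_{X'}-R'_{X'}=Q-C\epsilon\omega+dd^cu,\qquad\int u\,dV=0 .$$
The images of $Q$ and $C\epsilon\omega$ under $P^n$ have degree $O(\epsilon)$. On $X$, the current $dd^cu$ is a difference of positive closed currents of bounded mass. By the uniform version of Skoda's integrability theorem, $\int e^{c|u|}dV\le2$ with $c$ depending only on $X$ and $\omega$.

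The last term contributes $\lambda^{-n}\int(u\circ f^n)\varrho\,dV$ or $\lambda^{-n}\int(f^n_*u)\varrho\,dV$. We bound it by Proposition \ref{depth}, with $\nu$ proportional to $(1+|\varrho|)\,dV$.
\end{proof}

Let $\omega_n^\pm$ be the trace on $X$ of $P_\pm^n\overline\omega$. Thus $\omega_n^+=\lambda^{-n}f^{n*}\omega$ and $\omega_n^-=\lambda^{-n}f^n_*\omega$.

\begin{thm}\label{green}
There is $\delta<1$ such that $|\langle\omega^\pm_{n+1}-\omega^\pm_n,\Phi\rangle|\le C\delta^nN(\Phi)$. The limit $T^\pm$ is the trace of a non-zero diffuse b-current fixed by $P_\pm$, and its Lelong numbers vanish outside a countable set. If $R$ is as in Lemma \ref{lelong}, then $R_X$ is a multiple of $T^\pm$.
\end{thm}

\begin{proof}
For the estimate, take $l=\lfloor n/2\rfloor$ and apply Lemma \ref{compare}, with exponent $n-l$, to fixed multiples of $P^l\overline\omega$ and $P^{l+1}\overline\omega$. Their classes are exponentially close by Theorem \ref{bfj}.

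A limit point of the Ces\`aro means of $P^n\overline\omega$ is nef, is fixed by $P$, and has trace $T^\pm$. Lemmas \ref{diffuse} and \ref{lelong} apply to it.

For the last assertion, Theorem \ref{bfj} shows that $\{R\}$ is a multiple of $\theta^\pm$ and that $\{P^nR_{2n}\}\to\{R\}$. Now use Lemma \ref{compare} to compare $P^nR_{2n}$ with the corresponding multiple of the fixed b-current.
\end{proof}

Lemma \ref{compare} shows in the same way that any other K\"ahler form leads to multiples of the same currents $T^\pm$.

\begin{cor}\label{gap}
Let $S$ be a positive closed $(1,1)$ current with H\"older continuous potential in a coordinate bidisk, and let $\chi\ge0$ be a test function there. Then $b_n=\int\chi\,S\wedge\omega_n^\pm$ either has a positive limit or is $O(n\delta^n)$.
\end{cor}

The number $\delta$ does not depend on the H\"older exponent.

\begin{proof}
Write $S=dd^cu$, where $u$ has exponent $a$. Let $S_r=dd^cu_r$ be the mollification at scale $r$. Replacing $S$ by $S_r$ changes $b_n$ by $\int(u_r-u)\,dd^c\chi\wedge\omega_n^\pm=O(r^a)$. The same integration by parts bounds the first term of $N(\chi S_r)$. The form $dd^c\chi\wedge S_r$ has bounded mass and coefficients $O(r^{-2})$, so $N(\chi S_r)\le C\log(1/r)$. Taking $r^a=\delta^n$ gives $|b_{n+1}-b_n|\le Cn\delta^n$.
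\end{proof}

\section{Energy}
\noindent In this section we show that the orbits which stay away from $Y$ already have nearly maximal growth. As in [BD], the energy of a function $\phi$ is
$$\cE(\phi)=\int d\phi\wedge d^c\phi\wedge\omega .$$
A cutoff of small energy produces a nearly closed current. The use of this principle in dynamics goes back to [BS].

\begin{lem}\label{cacc}
Let $\phi$ be smooth with compact support in an open set. Let $u$ and $\alpha\ge0$ be a function and a $(1,1)$ form, smooth on that set, with $-K\le u\le0$ and $\alpha+dd^cu\ge0$. Put $a=\int\phi^2\alpha\wedge\omega$. Then
\begin{align*}
\int\phi^2\,du\wedge d^cu\wedge\omega&\le2Ka+4K^2\cE(\phi),\\
\int\phi^2(\alpha+dd^cu)\wedge\omega&\le2a+4K\cE(\phi).
\end{align*}
\end{lem}

\begin{proof}
Call the first integral $Q$. Apply Stokes' theorem to $\phi^2(u+K)\,d^cu\wedge\omega$, and then the Schwarz inequality. This gives $Q\le Ka+2K\sqrt{\cE(\phi)Q}$, and the first bound follows. The second follows from
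$$\int\phi^2dd^cu\wedge\omega\le2\sqrt{\cE(\phi)Q}\le2K\cE(\phi)+Q/2K .\qedhere$$
\end{proof}

\begin{lem}\label{test}
Let $E$ be an exceptional curve of a model $\Gamma$, lying over $q\in X$. There is a function $u\le-1$, smooth on $X-\{q\}$, with $u\ge A(E)\log\dist(\cdot,q)-O(1)$, such that $A(E)\omega+dd^cu$ extends to a smooth form $\alpha_E\ge0$ on $\Gamma$ with $\int_E\alpha_E=1$.
\end{lem}

\begin{proof}
For each curve $E'$ over $q$, let $Z_{E'}$ be the exceptional divisor whose intersection is $-1$ with $E'$ and $0$ with the other exceptional curves. It is the exceptional part of the pullback of a germ of curve at $q$ whose strict transform crosses $E'$ transversally at a generic point. That germ has multiplicity $\ord_{E'}\mathfrak m_q$. By (\ref{izumi}),
$$\ord_{E'}Z_E=-Z_E\cdot Z_{E'}=\ord_EZ_{E'}\le A(E)\ord_{E'}\mathfrak m_q .$$
So the ideal $\mathfrak a$ of functions vanishing along $Z_E$ contains $\mathfrak m_q^{A(E)}$. Since $H$ is very ample, $\mathfrak a\otimes\mathcal O(A(E)H)$ is generated by global sections $s_i$. By [Lip, Theorem 12.1], $\mathfrak a$ generates $\mathcal O_\Gamma(-Z_E)$. We take $u=\frac12\log\sum\|s_i\|^2$, minus a constant.
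\end{proof}

Fix a smooth convex increasing function $\tau$, equal to $\max(t,0)$ for $|t|\ge1/2$. For large $M$ put $w=\tau(1-g/M)$. Then $0\le w\le1$, $dd^cw\ge-\omega/M$, and $w=0$ where $g\ge2M$. As $M\to\infty$, $w\to1$ locally uniformly off $Y$. We set
$$\phi_n=\prod_{j<n}w\circ f^j,\qquad a_n=\int\phi_n^2\,\omega\wedge f^{n*}\omega,\qquad\cE_n=\cE(\phi_n).$$
The function $\phi_n$ has compact support in $U_n$. Lemma \ref{cacc}, with $u=w\circ f^n-1$, gives
\begin{equation}\label{rec}
\cE_{n+1}\le10\,\cE_n+4a_n/M,\qquad\cE_0=0 .
\end{equation}

\begin{thm}\label{survive}
If $\max(20,\kappa)<\Lambda<\lambda$, then $\limsup_n\Lambda^{-n}a_n>0$ for all large $M$.
\end{thm}

\begin{proof}
Suppose that $\Lambda^{-n}a_n\to0$ for a sequence of values $M\to\infty$. For each of them choose $n=n(M)$ to maximize $\Lambda^{-n}a_n$. For fixed $i$, $a_i$ tends to $\int\omega\wedge f^{i*}\omega\ge c\lambda^i$ as $M\to\infty$, so $n(M)\to\infty$. Maximality and (\ref{rec}) give
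\begin{equation}\label{pliss}
a_{n+j}\le\Lambda^ja_n,\qquad\cE_{n+j}\le\Lambda^ja_n/M\qquad(j\ge-n).
\end{equation}
The smooth positive forms $R_j^M=a_n^{-1}f_*^{n+j}(\phi_{n+j}^2\omega)$ have mass at most $\Lambda^j$. By the Schwarz inequality, $dR^M_j$ has mass $O(\Lambda^jM^{-1/2})$. After passing to a subsequence, $R^M_j$ converges for each $j\in\Z$ to a positive closed current $R_j$ on $X$. The mass of $R_0$ is one.

We claim that $R_0$ charges no prime divisor $V\subset X$. Fix $l\ge1$, and let $\Gamma$ be the smallest model on which $f^l$ is holomorphic. Consider the forms
$$\cR^M=\phi_l^2R^M_{-l}=a_n^{-1}f_*^{n-l}(\phi_n^2\omega)$$
on $\Gamma$. They satisfy $f^l_*\cR^M=R_0^M$.

Let $E\subset\Gamma$ be an exceptional curve over $q$. Then $q\notin U_l$. If $j<l$ is the first time at which $f^jq\in Y$, then $f^j$ is holomorphic near $q$. Hence $\phi_l$ vanishes on a ball of radius $ce^{-2M}$ about $q$, with $c$ independent of $M$. Put $K=3A(E)M$. For large $M$, we may replace the function $u$ of Lemma \ref{test} by a regularized maximum of $u$ and $-K$ without changing it on $\supp\phi_l$. Pull this function and $A(E)\omega$ back by $f^{n-l}$, and apply Lemma \ref{cacc} with $\phi=\phi_{n-l}$. Using (\ref{pliss}), we get
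\begin{equation}\label{bubble}
\int\cR^M\wedge\alpha_E\le a_n^{-1}\big(2A(E)a_{n-l}+4K\cE_{n-l}\big)\le14A(E)\Lambda^{-l}.
\end{equation}

The model $\Gamma$ has a K\"ahler form $C\omega+dd^cu$, where $u$ has logarithmic poles at the points $q$. The same argument, applied to this form, shows that $\cR^M$ has bounded mass on $\Gamma$. Let $\cR$ be a limit point. It is closed by (\ref{pliss}), and $f^l_*\cR=R_0$. By (\ref{bubble}), $\ord_E\cR\le14A(E)\Lambda^{-l}$ for exceptional $E$. The same bound holds for the other curves of $\Gamma$, since $R_{-l}$ has mass at most $\Lambda^{-l}$. Therefore
$$\ord_VR_0=\sum_{f^lE=V}d_l(E)\ord_E\cR\le14\,c_l^-\Lambda^{-l}\le C(\kappa/\Lambda)^l .$$
Letting $l\to\infty$ proves the claim.

Let $\widetilde R_j$ be the diffuse part of $\overline{R_j}$. Outside curves defined over $\kk$, the map $f$ is a covering and $w\to1$. Hence $f_*\widetilde R_j=\widetilde R_{j+1}$. These b-currents are nef, so their classes have norm $O(\Lambda^j)$. The number $\lambda^{-j}\{\widetilde R_j\}\cdot\theta^+$ is independent of $j$ and tends to zero as $j\to+\infty$, so it vanishes. By the claim and Theorem \ref{bfj},
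$$1=\deg\widetilde R_0=\deg f^j_*\widetilde R_{-j}\le C\lambda_2^{j/2}\Lambda^{-j}$$
for all $j\ge0$. This is impossible.
\end{proof}

\begin{cor}\label{compact}
For every $\Lambda<\lambda$ there is an ergodic invariant measure with compact support in $X-Y$ and entropy greater than $\log\Lambda$.
\end{cor}

\begin{proof}
We may increase $\Lambda$. We may also replace $f$ by an iterate $f^N$ and $Y$ by a curve containing $X-U_N$. So we can assume that Theorem \ref{survive} applies to some $\Lambda'>\Lambda$. Fix a large $M$ and let $\eta>0$.

The map $f$ is smooth near the compact set $\{g\le2M\}$, so Yomdin's reparametrization theorem [Y], [Gro] applies along orbits in this set. It gives $\epsilon>0$ such that every $(n,\epsilon)$ Bowen ball centered in $\supp\phi_n$ is covered by $Ce^{\eta n}$ smooth images $\psi$ of a cube with $\|D(f^j\circ\psi)\|\le1$ for $j\le n$. Each such ball contributes at most $Ce^{\eta n}$ to $a_n$. So for infinitely many $n$, $\supp\phi_n$ contains an $(n,\epsilon)$-separated set of at least $c(\Lambda'e^{-\eta})^n$ points.

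The proof of the variational principle [KH, \S4.5] turns these sets into an invariant measure on $\{g\le2M\}$ with entropy at least $\log\Lambda'-\eta$. Take $\eta$ small and pass to an ergodic component.
\end{proof}

\section{Stable and Unstable Disks}
\noindent Fix $\Lambda$ with $\max(\lambda_2,\delta\lambda)<\Lambda<\lambda$, and let $\D$ be the unit disk.

\begin{prop}\label{katok}
There are holomorphic coordinates $(x,y)$ near the closure of a bidisk $B=\D^2\subset X$, integers $p\ge1$ and $b>\Lambda^p$, and functions $\xi_i,\zeta_i$ $(1\le i\le b)$, holomorphic near $\overline B$ with $C^1$ norm at most $1/10$, such that:
\begin{itemize}
\item the sets $B_i=\{(\xi_i(s,t),t):(s,t)\in\overline B\}$ are disjoint and contained in $U_{p+1}$;
\item $f^p$ is injective on $B_i$, and $f^p(\xi_i(s,t),t)=(s,\zeta_i(s,t))$.
\end{itemize}
\end{prop}

\begin{proof}
This is Katok's horseshoe construction [KH, \S S.5], carried out in the natural extension (compare [Ch]). We recall how it gives the stated form.

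Let $\nu$ be the measure of Corollary \ref{compact}. Its entropy exceeds $\log\lambda_2$, so by [DT] it has one positive and one negative exponent. By Katok's entropy formula and recurrence, there is $\epsilon>0$ with the following property. For arbitrarily large $p$, any set of two-sided orbits of positive measure contains more than $\Lambda^p$ orbits which are $(p,\epsilon)$-separated and return to the set at time $p$.

Since $f$ is a local biholomorphism near $\supp\nu$, almost every two-sided orbit carries holomorphic Pesin charts. In these charts $f$ is injective and $C^1$ close to a diagonal hyperbolic map. We take the charts of diameter less than $\epsilon/3$ and disjoint from $Y$. Choose a set of positive measure on which they are all close to a single chart, and let $B$ be a smaller bidisk in that chart. The graph transform along each separated returning orbit gives a pair $(\xi_i,\zeta_i)$. Separation makes the $B_i$ disjoint.
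\end{proof}

A \emph{horizontal graph} is the graph $y=\varphi(x)$ of a holomorphic function on $\D$ with $|\varphi|\le1/2$. We parametrize it by $x$. Vertical graphs are defined symmetrically. A horizontal and a vertical graph meet transversally in exactly one point, which depends continuously on them.

Each of the $b$ branches of $f^p$ maps part of any horizontal graph onto a horizontal graph. The inverse branches do the same for vertical graphs. So each infinite forward itinerary $\mathbf i$ determines a vertical graph $W^s_{\mathbf i}$, and each backward itinerary determines a horizontal graph $W^u_{\mathbf i}$. We call these graphs \emph{leaves}. Using the uniform Bernoulli measure on itineraries, set
$$S^s=\int[W^s_{\mathbf i}]\,d\mathbf i,\qquad S^u=\int[W^u_{\mathbf i}]\,d\mathbf i .$$
Fix a test function $0\le\chi\le1$ on $B$, equal to one on $\frac12\overline B$.

\begin{lem}\label{positive}
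The currents $S^s,S^u$ have H\"older continuous potentials. The integrals $\int\chi\,S^s\wedge\omega_n^-$ and $\int\chi\,S^u\wedge\omega_n^+$ have positive limits.
\end{lem}

\begin{proof}
We first show that for some $a>0$ and either family of leaves,
\begin{equation}\label{frost}
\text{the leaves meeting a ball of radius $r$ have measure at most $Cr^a$.}
\end{equation}
Let $K$ be a Lipschitz constant for the branches and their inverses. Vertical leaves meeting a ball of radius $cK^{-n}$ share their first $n$ symbols, so they have measure at most $b^{-n}$. If a horizontal leaf meets such a ball, then the center has a regular preimage under $f^{pn}$ whose orbit follows the last $n$ symbols of the leaf. Different words give different preimages, so these leaves have measure at most $(\lambda_2^p/b)^n$. This proves (\ref{frost}).

A potential for $S^u$ is $\int\log|y-\varphi_{\mathbf i}(x)|\,d\mathbf i$. By (\ref{frost}), truncating the logarithm at $\log r$ changes it by $O(r^a)$. The truncated function is $O(1/r)$-Lipschitz. So the potential is H\"older continuous, and the same holds for $S^s$.

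Each leaf has $b^n$ full graphs as images or preimages, under $f^{pn}$, of its part in $\frac12B$. At time $pn$, both integrals are therefore at least $c(b/\lambda^p)^n\ge c(\Lambda/\lambda)^{pn}$. Since $\Lambda/\lambda>\delta$, Corollary \ref{gap} finishes the proof.
\end{proof}

\begin{lem}\label{cross}
Let $\phi:\D\to X$ be holomorphic, with an isolated intersection with a vertical leaf. Then some composition of branches maps the $\phi$-image of a relatively compact subdisk onto a horizontal graph, univalently in the parameter. The same composition works for all maps near $\phi$. The corresponding statement holds for horizontal leaves and inverse branches.
\end{lem}

\begin{proof}
For a transverse intersection this is the inclination lemma, so we reduce to that case. Let $k$ be the multiplicity of the intersection, and let $D\subset\D$ be a small disk isolating it. Let $D_n\subset D$ be the set on which $\phi$ follows the first $n$ symbols of the leaf.

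For large $n$, Rouch\'e's theorem shows that $x\circ f^{pn}\circ\phi:D_n\to\D$ is proper of degree $k$. As $D_n$ is planar, there are at most $2k$ critical values. The curve $f^{pn}\phi(D_n)$ lies exponentially close to a horizontal graph $G_n$. By (\ref{frost}), there are $r>0$, independent of $n$, and a vertical leaf which meets $G_n$ at a point whose abscissa is at distance more than $r$ from the critical values. Near this point, $f^{pn}\phi(D_n)$ contains a graph $C^1$ close to $G_n$. That graph crosses the leaf transversally.

The argument does not use disjointness of the leaves, so it also applies to horizontal ones.
\end{proof}

Let $\Delta$ be the union of $Y$ with sufficiently many hyperplane sections in general position. Then $X-\Delta$ is hyperbolically embedded in $X$ [Gre]. This means that the holomorphic maps $\D\to X-\Delta$ are uniformly Lipschitz for the Poincar\'e metric. So are the maps $f^j\circ\phi$ with $\phi:\D\to B_i$ holomorphic and $j\le p$. Fix a common Lipschitz constant, and let $\cF$ be the compact space of all holomorphic maps $\D\to X$ with that constant.

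Let $L$ be a generic hyperplane section. Consider holomorphic maps $\psi:\D\to U_{n+1}$ such that $f^j\circ\psi\in\cF$ for $0\le j\le n$. We call $\psi$ an \emph{unstable disk} of $(L,n)$ if $\psi(\D)\subset L$ and $f^n\circ\psi$ is a parametrized horizontal graph. We call it a \emph{stable disk} of $(L,n)$ if it is a parametrized vertical graph and $f^n\psi(\D)\subset L$. Distinct disks of the same kind have disjoint images.

\begin{thm}\label{count}
For large $n$, the average over $L$ of the number of unstable disks of $(L,n)$ lies between $c\lambda^n$ and $C\lambda^n$. The same is true for stable disks.
\end{thm}

\begin{proof}
The upper bounds hold because $f^n(L)$ and $f^{-n}(L)$ have area $O(\lambda^n)$.

In the unstable case let $\Sigma=L$, $\iota=f^n|_L$ and $S=S^s$. In the stable case let $\iota:\Sigma=\Sigma_n\to X$ be the normalization of $f^{-n}(L)$, and let $S=S^u$. In both cases, let $\Sigma^*$ be the set of points of $\Sigma$ whose images under $f^j$, $0\le j\le n$, avoid $\Delta$. The number of punctures is at most $C\sum_j\lambda^j$ or $C\sum_j\lambda_2^j\lambda^{n-j}$, and so it is $O(\lambda^n)$.

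The map $\Sigma_{j+1}\to\Sigma_j$ has degree $\lambda_2$. It is branched only over the $O(\lambda^j)$ points lying on a fixed curve of $X$. By the Riemann--Hurwitz formula and (\ref{small}), the Euler characteristic of $\Sigma_n$ is at least $-C\lambda^n$. So in both cases $\Sigma^*$ has Poincar\'e area $O(\lambda^n)$.

The unit tangent bundle of $\Sigma^*$ parametrizes the universal covering maps $\pi:\D\to\Sigma^*$ of its components. Push the Liouville measure forward by $\pi\mapsto\iota\circ\pi$, multiply by $\lambda^{-n}$, and average over $L$. This gives measures $\vartheta_n$ of bounded mass on $\cF$. Fix a radial test function $\beta\ge0$ on $\D$, not identically zero, and put
$$\Psi(\phi)=\int_\D\beta\cdot\phi^*(\chi S).$$
Since $S$ has continuous potential, $\Psi$ is continuous on $\cF$, and $\iota^*S$ gives no mass to the punctures. By Fubini's theorem, $\int\Psi\,d\vartheta_n$ is a fixed positive multiple of the integral in Lemma \ref{positive}. So for some $c>0$, the compact set $\cF'=\{\Psi\ge c\}$ satisfies $\vartheta_n(\cF')\ge c$ for large $n$.

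Every $\phi\in\cF'$ has an isolated intersection with a leaf. By compactness, the compositions in Lemma \ref{cross} can be taken of a common length $l$, and the subdisks inside a fixed compact set $Q\subset\D$. Thus if $\iota\circ\pi\in\cF'$, then $\pi(Q)$ contains the center of an unstable disk of $(L,n+pl)$, or the image under $f^{pl}$ of the center of a stable one. The maps $\pi$ for which $\pi(Q)$ contains a given point have bounded Liouville measure. Hence the average number of centers is at least $c\lambda^n$.
\end{proof}

\section{Invariant Measure}
\noindent We record an unstable disk $\psi$ of $(L,n)$ as the sequence $h=(h_{-j})_{j\ge0}$ with $h_{-j}=f^{n-j}\circ\psi$. We record a stable disk as $v=(v_j)_{j\ge0}$ with $v_j=f^j\circ\psi$. The entries with $j>n$ are taken to be a fixed constant map. Let $\rho^u_n$ and $\rho^s_n$ be $\lambda^{-n}$ times the counting measures on these sequences, averaged over $L$. They are measures on a compact product of copies of $\cF$.

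Let $\sigma$ be the shift on $\hat X=X^{\Z}$. Given $h$ and $v$, there are unique $s,t$ with $h_0(s)=v_0(t)$. We define a continuous map by
$$\Pi(h,v)=(\dots,h_{-1}(s),h_0(s),v_1(t),\dots)\in\hat X .$$
Let $\hat\nu_{i,j}$ be the image of $\lambda^{-i-j}\omega\wedge f^{(i+j)*}\omega$ under the map which writes the orbit of a point in the positions $-i,\dots,j$ and the same constant elsewhere. This measure is $\lambda^{-i-j}$ times the average of the counting measures on $L\cap f^{-i-j}L'\cap U_{i+j}$. Distinct pairs of disks give distinct points of this set. Therefore
$$\Pi_*(\rho_i^u\otimes\rho_j^s)\le\hat\nu_{i,j}.$$

Average over $0\le i,j<n$ and let $n\to\infty$ along a subsequence. We obtain finite measures $\rho^u,\rho^s$, which are non-zero by Theorem \ref{count}, and a finite $\sigma$-invariant measure $\hat\nu$, such that
\begin{equation}\label{product}
m:=\Pi_*(\rho^u\otimes\rho^s)\le\hat\nu .
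\end{equation}

\begin{lem}\label{disks}
The measures $\rho^u$ and $\rho^s$ have the following properties.
\begin{itemize}
\item[(a)] On $B$ we have $\int[h_0]\,d\rho^u\le T^-$ and $\int[v_0]\,d\rho^s\le T^+$. The distributions of $h_0$ and $v_0$ have no atoms.
\item[(b)] For almost every $h$ and $v$, all entries omit $Y$, and $f$ maps each entry to the next.
\item[(c)] For almost every $h$ and $v$, locally uniformly on $\D$,
$$\|h_{-j}'\|=O(j\lambda^{-j/2}),\qquad\|v_j'\|=O(j(\lambda_2/\lambda)^{j/2}).$$
\item[(d)] The pairs $(h,v)$ for which $h_{-l}(\D)$ meets $v_0(\D)$ have measure at most $C\lambda^{-l}$.
\item[(e)] If $v,\tilde v\in\supp\rho^s$ and $j\ge0$, then $v_j$ has no isolated intersection with $\tilde v_0(\D)$.
\end{itemize}
\end{lem}

\begin{proof}
The inequalities in (a) are limits of the corresponding ones for $\omega_n^\pm$. An atom would give $T^\pm$ positive Lelong numbers along a disk, contrary to Theorem \ref{green}.

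By Hurwitz's theorem, each entry either omits $Y$ or takes its values in $Y$. In the second case $h_0$ or $v_0$ lies in one of countably many algebraic curves, namely the total images and preimages of $Y$. This has measure zero by (a), and (b) follows.

Disjointness of the disks and lower semicontinuity of area give
$$\int\area(h_{-j})\,d\rho^u\le C\lambda^{-j},\qquad\int\area(v_j)\,d\rho^s\le C(\lambda_2/\lambda)^j .$$
For maps in $\cF$, the Cauchy estimates bound the derivative on compact sets by a multiple of the square root of the area. So (c) follows from the Borel--Cantelli lemma.

For (d), let $h$ come from $(L,i)$, with $i\ge l$, and let $v$ come from $(L',j)$. An intersection gives a point of $L\cap f^{-(i-l+j)}L'\cap U_{i-l+j}$, and this point determines the pair. So such pairs have $\rho^u_i\otimes\rho^s_j$ measure at most $C\lambda^{-l}$. Having an isolated intersection is an open condition, so for those pairs the bound passes to the limit. If the intersection is not isolated, then by (b) $h_0$ contains an open piece of $f^l(v_0(\D)\cap U_l)$. For given $v$ this leaves countably many possibilities for $h_0$, which have measure zero by (a).

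For (e), let $v$ and $\tilde v$ come from $(L,i)$ and $(L',i')$, with $i\ge j$. An intersection gives a point $z\in U_{\max(i,j+i')}$ with $f^iz\in L$ and $f^{j+i'}z\in L'$, and $z$ determines the pair. So such pairs have measure at most
$$\lambda^{-i-i'}\int f^{i*}\omega\wedge f^{(j+i')*}\omega\le C_j(\lambda_2/\lambda^2)^{\min(i,i')},$$
where the integral is taken over $U_{\max(i,j+i')}$. The open set of pairs with an isolated intersection therefore has $\rho^s\otimes\rho^s$ measure zero, and so it misses the support.
\end{proof}

We now apply Hopf's argument. Fix $q\ge1$. For $\hat\nu$-almost every point, the forward and backward empirical measures under $\sigma^q$ converge to the same ergodic probability measure. At the point $\Pi(h,v)$, Lemma \ref{disks}(c) shows that the forward limit depends only on $v$ and the backward limit only on $h$. By (\ref{product}) and Fubini's theorem, the limit is one and the same measure $\hat\mu_q$ for $m$-almost every point.

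The restriction of $\hat\nu$ to the generic points of $\hat\mu_q$ is a multiple of $\hat\mu_q$. Hence $m\le C\hat\mu_q$. By Lemma \ref{disks}(b) and ergodicity, $\hat\mu_q$ is carried by orbits of $f$ in $X-Y$. It is thus the natural extension of its marginal $\mu_q$, which is invariant and ergodic for $f^q$. We define
$$\mu=\mu_1,\qquad\hat\mu=\hat\mu_1 .$$

\begin{thm}\label{generic}
The measure $\mu$ is ergodic for every iterate of $f$, and $\omega\wedge T^+$ almost every point is generic for $\mu$.
\end{thm}

\begin{proof}
Let $G\subset\bigcap U_n$ be the set of points which are generic for $\mu_q$ under $f^q$. By Lemma \ref{disks}(c), $G$ contains $v_0(\D)$ for almost every $v$. So $S_0=\int[v_0]\,d\rho^s$ satisfies $S_0\le1_GT^+$.

Let $R_n$ be the trivial extension from $U_n$ of $\lambda^{-n}f^{n*}(\chi S_0)$. Then $R_n\le T^+$, and $R_n\le1_GT^+$ when $q$ divides $n$. Every vertical graph meets every horizontal graph in $\frac12\overline B$. So the mass of $R_n$ is at least the product of the masses of $\rho^u_n$ and $\rho^s$, which is bounded below for large $n$. By the Schwarz inequality, $dR_n=\lambda^{-n}f^{n*}(d\chi\wedge S_0)$ has mass $O((\lambda_2/\lambda)^{n/2})$.

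Choose a sequence of multiples $n$ of $q$ along which $R_{n-j}$ converges for every $j\ge0$. The limits are closed and dominated by $T^+$, so they charge no curve. Their strict transforms are diffuse b-currents of bounded degree, and each is the image of the next under $P_+$. By Theorem \ref{green}, $\lim R_n=cT^+$ with $c>0$. Thus $cT^+\le1_GT^+$, which means that $T^+$ is carried by $G$.

Since $f^*T^+=\lambda T^+$ on $U_1$, the current $T^+$ is also carried by $f^{-1}G$. Hence $f_*\mu_q=\mu_q$, and $\omega\wedge T^+$ almost every point is generic for $\mu_q$ under $f$. Comparing with the case $q=1$ gives $\mu_q=\mu$.
\end{proof}

\section{Mixing}
\noindent We use the following form of Hopf's argument, due to Coud\`ene [Co]. Suppose that a homeomorphism $\sigma$ of a compact metric space preserves a probability measure, and let $\varphi\in L^2$. Then every weak limit point $\psi$ of $\varphi\circ\sigma^n$ has this property: outside a null set, $\psi$ takes equal values at any two points which are forward asymptotic or backward asymptotic.

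\begin{thm}\label{mixing}
The measure $\mu$ is mixing.
\end{thm}

\begin{proof}
Let $\psi$ be such a limit point in $L^2(\hat\mu)$. It is enough to show that $\psi$ is constant. Each $\psi\circ\sigma^j$, $j\in\Z$, is also a limit point. By Lemma \ref{disks}(c) and Fubini's theorem, it is equal to a constant $\gamma_j$ almost everywhere for $m$.

Let $G=\{dm/d\hat\mu>0\}$. Then $\psi=\gamma_j$ almost everywhere on $\sigma^jG$, and by ergodicity these sets cover almost all of $\hat X$. Choose $q\ge1$ with $\hat\mu(G\cap\sigma^qG)>0$. Then $\gamma_{j+q}=\gamma_j$ for all $j$, so $\psi$ is invariant under $\sigma^q$. It is constant by Theorem \ref{generic}.
\end{proof}

\section{Entropy and Lyapunov Exponents}
\noindent We do not know that $\log\|Df\|$ is $\mu$-integrable, so we cannot apply Pesin theory to $\mu$. As in [Du] and [DDG], we compute the entropy from a measurable partition. We use stable disks for this, since they do not cross one another.

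Let $\cL$ be the compact family of graphs $v_0(\D)$ with $v\in\supp\rho^s$. They are pairwise disjoint by Lemma \ref{disks}(e). By Fubini's theorem we can fix $r\in(\frac12,1)$ such that
\begin{equation}\label{boundary}
\sum_{j\ge1}\mu\{z:\dist(z,\partial(rB))<j^{-2}\}<\infty .
\end{equation}
Let $\cP$ be the partition of $X$ into the sets $V\cap rB$, $V\in\cL$, and the complement of their union. Let $\cP_l$ be the measurable partition of $\hat X$ which records $\cP(x_j)$ for all $j\ge-l$.

\begin{lem}\label{open}
For almost every $(h,v)$, with intersection point $v_0(t)$, there is $\epsilon>0$ such that $\cP(v_j(t'))=\cP(v_j(t))$ for all $j\ge0$ and $|t'-t|<\epsilon$.
\end{lem}

\begin{proof}
By (\ref{boundary}) and the Borel--Cantelli lemma, the distance from $v_j(t)$ to $\partial(rB)$ is at least $c(1+j)^{-2}$. By Lemma \ref{disks}(c), there is a disk $D$ about $t$ such that no $v_j(D)$ meets $\partial(rB)$. If $v_j(D)$ lies outside $rB$, it lies in one atom of $\cP$. If it lies inside, then by Lemma \ref{disks}(e) it is either contained in a graph of $\cL$ or disjoint from all of them.
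\end{proof}

\begin{thm}\label{entropy}
We have $h_\mu(f)=h_{\rm top}(f)=\log\lambda$.
\end{thm}

\begin{proof}
Only the lower bound for $h_\mu(f)$ needs proof. Suppose that $h_\mu(f)<\eta<\log\lambda$. The conditional entropy $H(\cP_1|\cP_0)$ is at most $h_\mu(f)$, by [R, \S9]. Call an atom of $\cP_l$ \emph{large} if its conditional measure in the atom of $\cP_0$ containing it is at least $e^{-\eta l}$. The conditional information of $\cP_l$ given $\cP_0$ is a Birkhoff sum of that of $\cP_1$ given $\cP_0$. So by the ergodic theorem, the $\hat\mu$-measure of the union of the large atoms tends to one. Each atom of $\cP_0$ contains at most $e^{\eta l}$ of them.

Let $K$ be a large constant. Call $V\in\cL$ \emph{light} at time $l$ if
$$\rho^u\{h:h_{-l}(\D)\cap V\ne\emptyset\}\le K\lambda^{-l}.$$
By Lemma \ref{disks}(d), the orbits for which $x_0$ is not on a light graph have $m$-measure at most $C/K$. Choose $\epsilon_0>0$ so that $G=\{dm/d\hat\mu\ge\epsilon_0\}$ has positive measure. By ergodicity, $\hat\mu(G\cap\sigma^lG)\ge\hat\mu(G)^2/2$ for infinitely many $l$. On $G$ we have $\hat\mu\le m/\epsilon_0$. So if $K$ is large enough, there is $c_0>0$ such that for these $l$,
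\begin{equation}\label{light}
m\{x_{-l}\text{ lies in $rB$, on a graph which is light at time }l\}\ge c_0 .
\end{equation}

Choose $\epsilon$ so that Lemma \ref{open} holds with this $\epsilon$ outside a set of pairs of measure $c_0/3$. Choose a finite $\epsilon$-dense subset $\{t_1,\dots,t_k\}$ of $\frac12\overline\D$. For the remaining pairs, the $\cP_0$-atom of $\Pi(h,v)$ is one of the $k$ atoms determined by the sequences $(v_j(t_i))_{j\ge0}$. For large $l$, after discarding another set of measure $c_0/3$, the $\cP_l$-atom of $\Pi(h,v)$ is large. Then $\cP(x_{-l})$ belongs to a list of at most $ke^{\eta l}$ atoms, and this list depends only on $v$.

Now $x_{-l}\in h_{-l}(\D)$. For fixed $v$, each light graph in the list accounts for a set of $h$ of measure at most $K\lambda^{-l}$. Integrating in $v$ and using (\ref{light}) gives
$$c_0/3\le CkKe^{\eta l}\lambda^{-l}$$
for infinitely many $l$. This contradicts $\eta<\log\lambda$.
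\end{proof}

\begin{cor}
The measure $\mu$ gives no mass to curves.
\end{cor}

\begin{proof}
An ergodic measure of positive entropy has no atoms. Suppose that $\mu(V)>0$ for an irreducible curve $V$. By recurrence, some $f^n$ induces a self-map of $V$, and its degree is at most $\lambda_2^n$. By Theorem \ref{generic}, $\mu(V)=1$. Then $h_\mu(f)\le\log\lambda_2$, contrary to Theorem \ref{entropy}.
\end{proof}

\begin{thm}
For $\hat\mu$-almost every orbit there is a basis $e^s,e^u$ of $T_{x_0}X$ satisfying the bounds stated in the Introduction.
\end{thm}

\begin{proof}
At $\Pi(h,v)$, take the tangent vectors to $v_0$ and $h_0$. They are independent, and the bounds follow from Lemma \ref{disks}(b) and (c). So the conclusion holds on a set of positive $\hat\mu$-measure. It is invariant under the shift, because $Df$ is invertible along almost every orbit. By ergodicity it holds almost everywhere.
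\end{proof}

This completes the proof of the Theorem in the Introduction. In particular, whenever Oseledec's theorem applies to $\mu$, its Lyapunov exponents satisfy
$$\chi^-\le-\tfrac12\log(\lambda/\lambda_2)<0<\tfrac12\log\lambda\le\chi^+ .$$

\bigskip
\centerline{\bf References}
\medskip
{\parindent0pt\parskip3pt

[BD] E. Bedford and J. Diller, Energy and invariant measures for birational surface maps, Duke Math. J. 128 (2005), 331--368.

[BLS] E. Bedford, M. Lyubich and J. Smillie, Polynomial diffeomorphisms of $\C^2$. IV, Invent. Math. 112 (1993), 77--125.

[BS] E. Bedford and J. Smillie, Polynomial diffeomorphisms of $\C^2$. III, Math. Ann. 294 (1992), 395--420.

[BDJ] J. Bell, J. Diller and M. Jonsson, A transcendental dynamical degree, Acta Math. 225 (2020), 193--225.

[BFJ] S. Boucksom, C. Favre and M. Jonsson, Degree growth of meromorphic surface maps, Duke Math. J. 141 (2008), 519--538.

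[Ch] Y. M. Chung, Shadowing property of non-invertible maps with hyperbolic measures, Tokyo J. Math. 22 (1999), 145--166.

[Co] Y. Coud\`ene, On invariant distributions and mixing, Ergodic Theory Dynam. Systems 27 (2007), 109--112.

[De1] J.-P. Demailly, Regularization of closed positive currents and intersection theory, J. Algebraic Geom. 1 (1992), 361--409.

[De2] J.-P. Demailly, Monge--Amp\`ere operators, Lelong numbers and intersection theory, in {\sl Complex Analysis and Geometry}, Plenum, 1993, 115--193.

[DT] H. De Th\'elin, Sur les exposants de Lyapounov des applications m\'eromorphes, Invent. Math. 172 (2008), 89--116.

[DDG] J. Diller, R. Dujardin and V. Guedj, Dynamics of meromorphic maps with small topological degree. I, Indiana Univ. Math. J. 59 (2010); II, Comment. Math. Helv. 86 (2011); III, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010).

[DF] J. Diller and C. Favre, Dynamics of bimeromorphic maps of surfaces, Amer. J. Math. 123 (2001), 1135--1169.

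[DR] J. Diller and R. Roeder, Energy, equilibrium measure and entropy for toric surface maps, arXiv:2509.04278.

[DS] T.-C. Dinh and N. Sibony, Une borne sup\'erieure pour l'entropie topologique d'une application rationnelle, Ann. of Math. 161 (2005), 1637--1644.

[Du] R. Dujardin, Laminar currents and birational dynamics, Duke Math. J. 131 (2006), 219--247.

[Fa] C. Favre, Points p\'eriodiques d'applications birationnelles de $\PP^2$, Ann. Inst. Fourier 48 (1998), 999--1023.

[FJ1] C. Favre and M. Jonsson, Brolin's theorem for curves in two complex dimensions, Ann. Inst. Fourier 53 (2003), 1461--1501.

[FJ2] C. Favre and M. Jonsson, Dynamical compactifications of $\C^2$, Ann. of Math. 173 (2011), 211--248.

[Gre] M. Green, The hyperbolicity of the complement of $2n+1$ hyperplanes in general position in $\PP_n$ and related results, Proc. Amer. Math. Soc. 66 (1977), 109--113.

[Gro] M. Gromov, Entropy, homology and semialgebraic geometry, Ast\'erisque 145--146 (1987), 225--240.

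[G1] V. Guedj, Entropie topologique des applications m\'eromorphes, Ergodic Theory Dynam. Systems 25 (2005), 1847--1855.

[G2] V. Guedj, Ergodic properties of rational mappings with large topological degree, Ann. of Math. 161 (2005), 1589--1607.

[JR] M. Jonsson and P. Reschke, On the complex dynamics of birational surface maps defined over number fields, J. Reine Angew. Math. 744 (2018), 275--297.

[KH] A. Katok and B. Hasselblatt, {\sl Introduction to the Modern Theory of Dynamical Systems}, with a supplement by A. Katok and L. Mendoza, Cambridge University Press, 1995.

[Li] X. Li, Counting periodic points of rational self-maps of projective varieties, arXiv:2611.32875.

[Lip] J. Lipman, Rational singularities, with applications to algebraic surfaces and unique factorization, Publ. Math. IH\'ES 36 (1969), 195--279.

[LZ] M. Luo and Q. Zhou, Measures of maximal entropy for meromorphic maps on compact K\"ahler manifolds, arXiv:2610.28617.

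[R] V. A. Rokhlin, Lectures on the entropy theory of measure-preserving transformations, Russian Math. Surveys 22 (1967), no. 5, 1--52.

[X] J. Xie, Algebraic dynamics and recursive inequalities, arXiv preprint, 2024.

[Y] Y. Yomdin, Volume growth and entropy, Israel J. Math. 57 (1987), 285--300.
\par}

\end{document}
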